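\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}

\theoremstyle{plain}
    \newtheorem{thm}{Theorem}[section]
    \newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
    \newtheorem{defn}[thm]{Definition}
    \newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\diam}{diam}

\title[Conjugacy of minimal diffeomorphisms]{Conjugacy of minimal diffeomorphisms is a complete orbit equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Dai, Deng, Shi, Wu and Yang proved, using disconnected spaces, that conjugacy of minimal systems is as complicated as any orbit equivalence relation of a Polish group. Peng proved that minimal homeomorphisms of the torus cannot be classified by countable structures. We show that the maximal complexity is already attained by the minimal $C^{\infty}$ diffeomorphisms of one closed manifold, for instance $S^{3} \times \T^{12}$. The proof rests on a smooth version of the Floyd-type extensions of Deeley, Putnam and Strung.
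\end{abstract}

\maketitle

\section{Introduction and statement of results}

A homeomorphism $\varphi$ of a compact metric space $X$ is \emph{minimal} if each of its orbits is dense. A \emph{factor map} from $(X, \varphi)$ to $(X', \varphi')$ is a continuous surjection $\pi: X \rightarrow X'$ with $\pi \circ \varphi = \varphi' \circ \pi$. If $\pi$ can be taken to be a homeomorphism, the two systems are \emph{conjugate}. They are \emph{flip conjugate} if $\varphi$ is conjugate to $\varphi'$ or to its inverse. Conjugacies are only required to be continuous, even when the systems are smooth.

On the circle, minimal homeomorphisms are classified by their rotation numbers. Smale proposed the classification up to conjugacy of the diffeomorphisms of an arbitrary closed manifold. Borel reducibility measures how hard such a problem is; see \cite{Buz, For} for this circle of questions. Foreman and Gorodetski \cite{ForGor} showed that, in dimension five and above, Smale's problem is at least as hard as isomorphism of countable graphs. Their diffeomorphisms are not minimal, and one may hope that the minimal ones, having no proper subsystems in which to store information, are easier to classify.

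Away from manifolds, the minimal case is now understood. Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak \cite{Deka} proved that conjugacy of Cantor minimal systems is not Borel, and Li and Peng \cite{LiPeng} that minimal compact systems cannot be classified by countable structures. Dai, Deng, Shi, Wu and Yang then found the exact complexity of both problems \cite{DaiCantor, Dai}. In particular, they confirmed Sabok's conjecture that every orbit equivalence relation of a Polish group reduces to conjugacy of minimal compact systems.

Less is known on manifolds. Peng showed that minimal diffeomorphisms of the $2$-torus have no complete numerical invariants \cite{PengDiff} and that minimal homeomorphisms of the torus cannot be classified by countable structures \cite{Peng}. To our knowledge, the exact complexity has not been determined, for minimal homeomorphisms or for minimal diffeomorphisms, on any closed manifold of dimension at least two which admits them.

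We determine it for a family of manifolds which includes examples in every dimension from $15$ on. The answer is that the problem is as hard as it could be, even for $C^{\infty}$ diffeomorphisms. This implies the theorem of \cite{Dai}.

Let us indicate where the difficulty lies. Our plan, like that of \cite{Dai}, is to record a compact space in the exceptional fibres of an extension, and to obtain conjugacies from the symmetries of one fixed minimal system. In \cite{Dai}, the space is read off from the connected components, and the symmetries come from permutations acting on a Cantor set. Neither is available on a connected manifold. Moreover, a non-trivial symmetry of a minimal system has no fixed points. So we need a very large group which acts freely on a manifold and commutes with a minimal diffeomorphism.

The key idea comes from the work of Deeley, Putnam and Strung \cite{DPS}, who generalized examples of Floyd \cite{Floyd} and of Gjerde and Johansen \cite{GjeJoh}. They label each edge of a Bratteli diagram by either the identity or a contraction of a compact space, such as a cube. Along an infinite path, the composed labels shrink the cube to a point if infinitely many of them are contractions, and leave a copy of it otherwise. The contracted copies are spread out so as to make the extension minimal.

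We use this device twice. First, we place a ball in the fibre of a skew product and arrange that every label either rescales the ball or shrinks it to a very small set. The composed labels are then equicontinuous on the ball, and this produces the symmetries. Secondly, we insert intervals which survive or shrink to points according to their position relative to a given closed set. This records the set in the dynamics.

Several other ingredients are borrowed. The Bratteli diagram is replaced by the approximation scheme of Anosov and Katok \cite{AnoKat} (see also \cite{FatHer, GlaWei}). Minimal extensions of torus translations which again act on a torus go back to Rees \cite{Rees}, and smooth ones were built with that scheme by Wang and Zhang \cite{WanZha}. The gradual switching along orbits in Lemma \ref{vertical} is in the spirit of Berg's technique in operator theory. The auxiliary spaces in Lemma \ref{coding} are modelled on the Lelek fan, and the idea of presenting a space as a space of path components is due to Harris \cite{Har}.

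We follow the usual terminology (see \cite{Gao}). If $E$ and $E'$ are equivalence relations on standard Borel spaces, then $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $f$ such that $x \mathrel{E} y$ exactly when $f(x) \mathrel{E'} f(y)$.

\begin{defn}
An equivalence relation $E$ on a standard Borel space is a \emph{complete orbit equivalence relation} if
\begin{enumerate}
\item $E$ is Borel reducible to the orbit relation of some Borel action of a Polish group, and
\item every such orbit relation is Borel reducible to $E$.
\end{enumerate}
\end{defn}

\begin{ex}
\label{ziel}
Give the non-empty closed subsets of $[0,1]^{\N}$ the Hausdorff metric. Zielinski \cite{Zie} proved that homeomorphism of these sets is a complete orbit equivalence relation.
\end{ex}

\begin{ex}
\label{upper}
Let $M$ be a closed manifold. For an open set $O \subseteq M$, the condition that every orbit meets $O$ is open in $\Homeo(M)$, by compactness. Hence the minimal elements form a $G_{\delta}$ subset of $\Diff^{r}(M)$, for $r = 0, 1, \ldots, \infty$, where $\Diff^{0} = \Homeo$. Conjugacy and flip conjugacy on this subset satisfy the first condition of the definition, as they are restrictions of the orbit relations of continuous actions of $\Homeo(M)$ and of $\Homeo(M) \times \Z/2\Z$ on $\Homeo(M)$.
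\end{ex}

From now on, $k \geq 1$ and $N$ is a closed connected smooth manifold of dimension $k+2$. We put $\T = \R/\Z$, regard $S^{3}$ as the group $SU(2)$ and let
\[
M = \T^{2} \times S^{3} \times N.
\]
Fix a smooth chart which identifies an open subset of $N$ with $\R^{k+1} \times \R$. It contains the sphere $\Sigma = S^{k} \times \{ 0 \}$, which we identify with $\R^{k} \cup \{ \infty \}$ by stereographic projection. Let $H_{0}$ be the group of diffeomorphisms of $\R^{k}$ which are joined to the identity by a smooth isotopy with compact support in the open unit ball. Let $H$ be the closure of $H_{0}$ in $\Homeo(\Sigma)$. Finally, fix a metric $d$ on $N$ and, for a non-empty closed set $Z \subseteq \Sigma$, let
\[
Y_{Z} = \{ (p, z, v) \in S^{3} \times N \times \R \mid |v| \leq d(z, Z) \}.
\]
This is $S^{3} \times N \times [-1,1]$ with each interval over $S^{3} \times Z$ collapsed to a point.

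Our two results are the following.

\begin{thm}
\label{family}
There are a translation of $\T^{2}$ and a continuous map $Z \mapsto \varphi_{Z}$, from the non-empty closed subsets of $\Sigma$ to $\Diff^{\infty}(M)$, with these properties.
\begin{enumerate}
\item Each $\varphi_{Z}$ is minimal and has a factor map $\pi_{Z}$ onto the translation. Every fibre of $\pi_{Z}$ is homeomorphic to $S^{3} \times N$ or to $Y_{Z}$, and there are fibres of each kind.
\item For every $h$ in $H$, the diffeomorphisms $\varphi_{Z}$ and $\varphi_{h(Z)}$ are conjugate.
\item If $\varphi_{Z}$ and $\varphi_{Z'}$ are flip conjugate, then $S^{3} \times Z$ and $S^{3} \times Z'$ are homeomorphic.
\end{enumerate}
\end{thm}

\begin{thm}
\label{main}
Let $N$ be a closed connected smooth manifold of dimension at least $10$ and let $r \in \{ 0, 1, \ldots, \infty \}$. On the minimal elements of $\Diff^{r}(\T^{2} \times S^{3} \times N)$, both conjugacy and flip conjugacy are complete orbit equivalence relations.
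\end{thm}

We do not claim that the bound on the dimension is sharp. The factor $S^{3}$ supplies a free action of a free group, and the argument says nothing about tori.

\section{The construction and proofs}

We write points of $M$ as $(t, y, p, z)$, with $t, y$ in $\T$. For $\alpha$ in $\T^{2}$, we let $R_{\alpha}$ be the translation of the coordinates $(t,y)$ by $\alpha$. We give $S^{3}$ a bi-invariant metric and $M$ the maximum metric. For continuous self-maps $f, g$ of a compact metric space, $d(f,g)$ is the uniform distance and $\Vert f \Vert = d(f, \id)$. If $g$ is a homeomorphism, then $d(f,g) = \Vert f g^{-1} \Vert$.

We begin by extending the elements of $H_{0}$ to $N$. In the chart, write $z = (r\xi, w)$, with $r \geq 0$, $\xi$ in $S^{k}$ and $w$ in $\R$. Let $|z|$ be the Euclidean norm, $D_{\rho} = \{ |z| \leq \rho \}$ and $D = D_{1}$. For $h$ in $H$, let
\[
|h| = 2 \sup \{ |h(x) - x| \mid x \in \R^{k} \}.
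\]
The sets $\{ |h| < \delta \}$ form a neighbourhood base at the identity of $H$. The Alexander isotopy is given by $h^{[a]}(x) = a h(x/a)$, for $0 < a \leq 1$, and $h^{[0]} = \id$. Since inverse stereographic projection is $2$-Lipschitz, $h^{[a]}$ moves each point of $S^{k}$ a Euclidean distance at most $|h|$.

For $0 < \eta < 1/2$, choose a smooth function $\chi_{\eta}: [0, \infty) \rightarrow [0,1]$ which is $1$ on $[0, 1+\eta]$ and $0$ on $[1 + 2\eta, \infty)$. For $h$ in $H_{0}$, define a homeomorphism $g_{h, \eta}$ of $N$, equal to the identity outside $D_{1+2\eta}$, by
\[
g_{h,\eta}(r\xi, w) = ( r \, h^{[a]}(\xi), w), \qquad a = \chi_{\eta}(|z|).
\]
It preserves $r$ and $w$, and it moves $z$ by at most $|h| \, |z|$. On $D_{1+\eta}$ it is given by $(r\xi, w) \mapsto (r \, h(\xi), w)$, so it restricts to $h$ on $\Sigma$. Let $\mathcal{G}$ be the group generated by all the $g_{h, \eta}$.

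Every element of $\mathcal{G}$ is a uniform limit of diffeomorphisms. It suffices to check this for $g_{h,\eta}$. Take a smooth isotopy $(h_{u})_{0 \leq u \leq 1}$ from $\id$ to $h$ as in the definition of $H_{0}$, and a smooth function $\kappa$ with values in $[0,1]$ which is $0$ on $[0, \delta]$ and $1$ on $[2\delta, \infty)$. Replacing $h$ by $h_{\kappa(r)\kappa(a)}$ in the formula gives a diffeomorphism. It differs from $g_{h,\eta}$ only where $r \leq 2\delta$ or $a \leq 2\delta$, and there both maps are uniformly close to the identity when $\delta$ is small.

By a \emph{path} we mean a smooth isotopy $\beta: \R \rightarrow \Diff^{\infty}(N)$ which equals $\id$ for $a \leq 0$ and has a constant value, $\beta(\infty)$, for large $a$. We call it \emph{$\epsilon$-slow} if
\[
\Vert g \, \beta(a') \beta(a)^{-1} g^{-1} \Vert \leq \epsilon \quad \text{whenever } g \in \mathcal{G} \text{ and } |a - a'| \leq 1.
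\]
It is essential that the bound is uniform in $g$.

\begin{lemma}
\label{slow}
For all $\epsilon > 0$ and $z, z'$ in $N$, there is an $\epsilon$-slow path $\beta$ with $\beta(\infty)(z) = z'$.
\end{lemma}

\begin{proof}
Write $z \sim z'$ if there is such a path. If $\beta$ and $\beta'$ are $\epsilon$-slow and $\beta$ is constant on $[m, \infty)$, then $a \mapsto \beta(m-a)\beta(\infty)^{-1}$ and $a \mapsto \beta'(a-m-1)\beta(a)$ are $\epsilon$-slow. Hence $\sim$ is an equivalence relation.

Let $C$ be the union of $N \setminus D_{2}$ and the axis $\{ r = 0 \}$. Each point of $C$ lies in a $\mathcal{G}$-invariant open coordinate ball $U$ of diameter at most $\epsilon$: take a ball disjoint from $D_{2}$, or a round ball centred on the axis. Every path supported in $U$ is $\epsilon$-slow, so $U$ lies in one class. As $C$ is connected, one class contains a neighbourhood of $C$.

It remains to bring a point of $D_{2} \setminus C$ near the axis. Let $\kappa$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3, \infty)$, and consider the smooth vector field
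\[
\kappa(|z|) \left( |z|^{2} (0,1) - w z \right).
\]
Its flow preserves $\xi$ and $|z|$ and satisfies $\dot{r} = -\kappa w r$, $\dot{w} = \kappa r^{2}$. The elements of $\mathcal{G}$ change only $\xi$, by a map depending only on $|z|$, so they commute with this flow. The forward trajectory of our point converges to the axis. Running the flow for long enough, at low enough speed, gives the required $\epsilon$-slow path.
\end{proof}

It is classical that $SU(2)$ contains a free group of infinite rank. After passing to a subsequence, we may assume that its basis $b_{1}, b_{2}, \ldots$ converges. The elements $b_{2j} b_{2j-1}^{-1}$ then tend to $1$ and freely generate a free group. Let $\mathcal{S}$ be the set of these elements. We let $SU(2)$ act freely on $S^{3}$ by $s \cdot p = p s^{-1}$. The symmetries of our system will be made from homeomorphisms of the form
\begin{equation}
\label{psi}
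\psi_{i}(t,y,p,z) = (t, y, s_{i} \cdot p, g_{i}(z)), \qquad s_{i} \in \mathcal{S}, \quad g_{i} = g_{h_{i}, \eta_{i}}.
\end{equation}
They commute with every $R_{\alpha}$.

Call a diffeomorphism of $M$ \emph{vertical} if it has the form
\[
(t,y,p,z) \mapsto (t, y, c(t) p, f_{t,p}(z)),
\]
with $c(t)$ in $SU(2)$, and call the maps $f_{t,p}$ its \emph{labels}. The vertical diffeomorphisms form a group, and each label of a composition is a composition of labels. The last condition of the next lemma is our version of the labelling in \cite{DPS}.

\begin{lemma}
\label{vertical}
Let $\psi_{1}, \ldots, \psi_{n}$ be as in \eqref{psi}, with $s_{1}, \ldots, s_{n}$ distinct. Let $q \geq 1$ be an integer, let $\epsilon > 0$ and let $O \subseteq M$ be open and non-empty. There is a vertical diffeomorphism $A$ such that
\begin{enumerate}
\item $c(t)$ and $f_{t,p}$ are $1/q$-periodic in $t$, and $A$ is the identity for $t$ near $0$,
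\item $d(A \psi_{i}^{\pm 1} A^{-1}, \psi_{i}^{\pm 1}) < \epsilon$, for $1 \leq i \leq n$,
\item each torus $\T^{2} \times \{ (p,z) \}$ meets $A^{-1}(O)$,
\item each label $f$ of $A$ either acts on $D$ as multiplication by a scalar in $(0,1]$, or satisfies $\diam f(D) < \epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the free group generated by $s_{1}, \ldots, s_{n}$, let $|\gamma|$ denote word length, and extend $s_{i} \mapsto g_{i}$ to a homomorphism $\gamma \mapsto g_{\gamma}$ from $\Gamma$ to $\mathcal{G}$. Choose a non-empty open box $V_{1} \times V_{2} \times V_{3} \times V_{4} \subseteq O$, where $V_{1}$ is an interval whose closure misses $\frac{1}{q}\Z$.

By Lemma \ref{slow} and compactness, there are finitely many $\epsilon/2$-slow paths $\beta_{j}$ such that the sets $\beta_{j}(\infty)^{-1}(V_{4})$ cover $N$. Choose a positive integer $m$ such that all these paths are constant on $[m, \infty)$.

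Let $\eta = \min \eta_{i}$. Let $(\Phi_{a})$ be the flow of the vector field $-\kappa(|z|) z$, where $\kappa$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[1+\eta, \infty)$. It commutes with every $g_{\gamma}$, and $\Phi_{a}(z) = e^{-a} z$ for $z$ in $D$ and $a \geq 0$. Since each $\beta_{j}(\R)$ is compact, we may choose $a_{0} > 0$ with
\begin{equation}
\label{crush}
\diam \left( g_{\gamma} \beta_{j}(a) g_{\gamma}^{-1} \Phi_{a_{0}}(D) \right) \leq \epsilon/2 \quad \text{for all } j, \text{ all } a \text{ and } |\gamma| < m.
\end{equation}
Next choose a large integer $m'$ and a smooth function $\lambda: \R \rightarrow [0, a_{0}]$, equal to $0$ for $a \leq -m'$ and to $a_{0}$ for $a \geq -1$, such that $\Vert \Phi_{\lambda(a') - \lambda(a)} \Vert \leq \epsilon/2$ when $|a - a'| \leq 1$. Put $\tilde{\beta}_{j}(a) = \beta_{j}(a) \Phi_{\lambda(a)}$, which is the identity for $a \leq -m'$. If $|a-a'| \leq 1$, then $a$ and $a'$ are both at most $0$ or both at least $-1$. In either case,
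\begin{equation}
\label{slowtilde}
\Vert g_{\gamma} \tilde{\beta}_{j}(a') \tilde{\beta}_{j}(a)^{-1} g_{\gamma}^{-1} \Vert \leq \epsilon/2 \quad \text{for all } \gamma \in \Gamma.
\end{equation}

As $\Gamma$ is countable and acts freely, there are non-empty open sets $U_{j} \subseteq V_{3}$ such that the sets $\gamma \cdot U_{j}$, for all $j$ and all $|\gamma| \leq m + m'$, are pairwise disjoint. Let $\phi_{j}: S^{3} \rightarrow [0,1]$ be smooth, compactly supported in $U_{j}$ and equal to $1$ on a non-empty open set $U_{j}'$. Let $\phi: \T \rightarrow [0,1]$ be smooth, $1/q$-periodic, equal to $0$ near $0$ and to $1$ on $V_{1}$. For $p$ in $U_{j}$ and $|\gamma| \leq m+m'$, set
\[
a = (m+m') \phi(t) \phi_{j}(p) - m' - |\gamma|
\]
and
\begin{equation}
\label{tau}
\tau(t, \gamma \cdot p) = g_{\gamma} \beta_{j}(a) g_{\gamma}^{-1} \Phi_{\lambda(a)} = g_{\gamma} \tilde{\beta}_{j}(a) g_{\gamma}^{-1}.
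\end{equation}
Elsewhere, let $\tau = \id$. Formula \eqref{tau} gives the identity if $\phi(t)\phi_{j}(p) = 0$ or if $|\gamma| = m+m'$. In particular, $\tau: \T \times S^{3} \rightarrow \Homeo(N)$ is continuous.

We claim that, if $s$ is one of the $s_{i}^{\pm 1}$, then
\begin{equation}
\label{almost}
\Vert \tau(t, s \cdot p') \, g_{s} \, \tau(t,p')^{-1} g_{s}^{-1} \Vert \leq \epsilon/2 \quad \text{for all } t, p'.
\end{equation}
This is clear if both values of $\tau$ are the identity. Otherwise, $p' = \gamma \cdot p$ with $p$ in some $U_{j}$ and $|\gamma|, |s\gamma| \leq m+m'$. The map in \eqref{almost} is then $g_{s\gamma} \tilde{\beta}_{j}(a') \tilde{\beta}_{j}(a)^{-1} g_{s\gamma}^{-1}$ with $|a - a'| = 1$, and \eqref{slowtilde} applies.

If $a \leq 0$ in \eqref{tau}, then $\tau$ acts on $D$ by the scalar $e^{-\lambda(a)}$. If $a > 0$, then $|\gamma| < m$ and $\lambda(a) = a_{0}$, so \eqref{crush} applies.

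Now replace each of the finitely many $g_{\gamma}$, $\gamma \neq 1$, in the middle expression of \eqref{tau} by a diffeomorphism close to it. This makes $\tau$ smooth and changes it by an arbitrarily small amount, uniformly. Nothing changes where $a \leq 0$ or $\gamma = 1$. We may therefore keep the bounds \eqref{crush} and \eqref{almost}, with $3\epsilon/4$ in place of $\epsilon/2$.

Finally, choose a smooth $1/q$-periodic map $c: \T \rightarrow SU(2)$, equal to $1$ near $0$, with $c(V_{1})$ so dense that $c(V_{1})p$ meets every $U_{j}'$, for every $p$. Define
\[
A(t,y,p,z) = (t, y, c(t)p, \tau(t, c(t)p)(z)).
\]
Conditions (1) and (4) hold by construction. The map $(t,y,p,z) \mapsto (t,y,c(t)p,z)$ commutes with each $\psi_{i}$, so (2) follows from \eqref{almost}. For (3), given $(p,z)$, pick $j$ with $\beta_{j}(\infty) \Phi_{a_{0}}(z)$ in $V_{4}$, then $t$ in $V_{1}$ with $c(t)p$ in $U_{j}'$, and any $y$ in $V_{2}$. Here $\gamma = 1$ and $a = m$, so $A(t,y,p,z)$ is in $O$.
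\end{proof}

We now construct the diffeomorphisms $\varphi_{Z}$. We do so for $Z$ in the compact space $\mathcal{K}$ of all closed subsets of $N$, in which $\emptyset$ is an isolated point; we put $d(z, \emptyset) = \infty$. We need smooth functions $\chi_{n}^{Z}: N \rightarrow [0,1]$, depending continuously on $Z$ in the $C^{\infty}$ topology, such that
\begin{equation}
\label{cutoff}
\chi_{n}^{Z}(z) = 0 \text{ if } d(z,Z) \leq 2^{-n-1}, \qquad
\chi_{n}^{Z}(z) = 1 \text{ if } d(z,Z) \geq 2^{-n}.
\end{equation}
To get them, take a finite smooth partition of unity $(\rho_{j})$ with supports of diameter less than $2^{-n-3}$, and a point $z_{j}$ in each support. Let $\chi_{n}^{Z} = \sum_{j} \kappa(2^{n} d(z_{j}, Z)) \rho_{j}$, where $\kappa: [0,\infty] \rightarrow [0,1]$ is continuous, $0$ on $[0, 5/8]$ and $1$ on $[7/8, \infty]$.

Fix a base $O_{1}, O_{2}, \ldots$ of non-empty open subsets of $M$ and a complete metric $d_{\infty}$ on $\Diff^{\infty}(M)$. Fix a sequence $h_{1}, h_{2}, \ldots$ in $H_{0}$, every tail of which is dense in $H$. Call $\alpha$ in $\T^{2}$ \emph{admissible} if it has prime order and non-zero first coordinate. Such points are dense.

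We shall choose admissible points $\alpha_{n}$, of order $q_{n}$, and diffeomorphisms $A_{n}$ and $E_{n}^{Z}$ which commute with $R_{\alpha_{n}}$. Each $A_{n}$ will be vertical. Each $E_{n}^{Z}$ will change only the coordinate $y$ and depend continuously on $Z$, and $E_{n}^{N}$ will be the identity. We write
\[
\Theta_{n} = A_{1} \cdots A_{n}, \qquad
\Theta_{n}^{Z} = A_{1} E_{1}^{Z} \cdots A_{n} E_{n}^{Z}, \qquad
B_{n}^{Z} = \Theta_{n}^{Z} \Theta_{n}^{-1},
\]
all of which are the identity for $n = 0$, and
\[
\varphi_{n}^{Z} = \Theta_{n}^{Z} R_{\alpha_{n+1}} (\Theta_{n}^{Z})^{-1}.
\]
We also let $\mu_{n}(\delta)$ be the supremum of $d(f(z), f(z'))$ over all labels $f$ of $\Theta_{n}$ and all $z, z'$ in $D$ with $|z - z'| \leq \delta$. By compactness, $\mu_{n}(\delta)$ tends to $0$ with $\delta$.

Start with any admissible $\alpha_{1}$, with $l_{0} = 1/100$ and with $\epsilon_{1} = 1$. Stage $n \geq 1$ consists of four choices, made in order.

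First, we choose $\psi_{n}$ as in \eqref{psi}, using the given $h_{n}$ and a new element $s_{n}$ of $\mathcal{S}$, so that
\begin{equation}
\label{newgen}
\Vert \Theta_{n-1} \psi_{n} \Theta_{n-1}^{-1} \Vert \leq \mu_{n-1}(|h_{n}|) + 2^{-n}.
\end{equation}
To see that this is possible, let $g = g_{h_{n}, \eta}$. A point $z$ moved by $g$ lies in $D_{1+2\eta}$. The radial retraction onto $D$ moves $z$ and $g(z)$ by at most $2\eta$, to two points at Euclidean distance at most $|h_{n}|$. Hence, for small $\eta$, every label $f$ of $\Theta_{n-1}$ satisfies $d(fg, f) \leq \mu_{n-1}(|h_{n}|) + 2^{-n-1}$. Fix such an $\eta = \eta_{n}$. Then \eqref{newgen} holds for all $s_{n}$ close enough to $1$.

Secondly, choose $\epsilon$ so that $\Theta_{n-1}$ sends points within $\epsilon$ of each other to points within $2^{-n}$ of each other. Let $A_{n}$ be given by Lemma \ref{vertical} for $\psi_{1}, \ldots, \psi_{n}$, $q_{n}$, $\epsilon$ and $\Theta_{n-1}^{-1}(O_{n})$. It commutes with $R_{\alpha_{n}}$, and conditions (2) and (4) of the lemma give
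\begin{align}
\label{oldgen}
d( \Theta_{n} \psi_{i}^{\pm 1} \Theta_{n}^{-1}, \Theta_{n-1} \psi_{i}^{\pm 1} \Theta_{n-1}^{-1} ) & \leq 2^{-n}, \qquad 1 \leq i \leq n, \\
\label{modulus}
\mu_{n}(\delta) & \leq \max \{ \mu_{n-1}(\delta), 2^{-n} \}.
\end{align}

Thirdly, choose $0 < w_{n} < 2^{-n-1}/q_{n}$ so that $A_{n}$ is the identity whenever $t$ is in
\[
I_{n} = \textstyle\frac{1}{q_{n}}\Z + (-w_{n}, w_{n}) \subseteq \T.
\]
This set has measure less than $2^{-n}$. Using the compactness of $\mathcal{K}$, choose $0 < l_{n} \leq l_{n-1}/2$ so that, for all $Z$ in $\mathcal{K}$ and $u, u'$ in $M$,
\begin{equation}
\label{length}
d(u,u') \leq 16 \, l_{n} \quad \text{implies} \quad d(B_{n-1}^{Z}(u), B_{n-1}^{Z}(u')) \leq 2^{-n}.
\end{equation}
As $\alpha_{n}$ is admissible, the boxes $j \alpha_{n} + (-w_{n}, w_{n}) \times (-2l_{n-1}, 2l_{n-1})$, $0 \leq j < q_{n}$, are disjoint. Let $v_{n}$ be a smooth vector field on $\T^{2}$ which points in the $y$-direction, is supported in these boxes, is invariant under translation by $\alpha_{n}$, and whose time-one map carries $\{ 0 \} \times [-l_{n}, l_{n}]$ onto $\{ 0 \} \times [-l_{n-1}, l_{n-1}]$. We define $E_{n}^{Z}(t,y,p,z)$ by letting $(t,y)$ flow along $v_{n}$ for time $\chi_{n}^{Z}(z)$. This changes $y$ by at most $4 l_{n-1}$, and is the identity unless $t$ is in $I_{n}$.

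Fourthly, we choose $\alpha_{n+1}$. Since $A_{n} E_{n}^{Z}$ commutes with $R_{\alpha_{n}}$, we have $\varphi_{n-1}^{Z} = \Theta_{n}^{Z} R_{\alpha_{n}} (\Theta_{n}^{Z})^{-1}$. So, for all $\alpha_{n+1}$ near $\alpha_{n}$,
\[
d_{\infty}(\varphi_{n}^{Z}, \varphi_{n-1}^{Z}) \leq \epsilon_{n} \quad \text{for all } Z \in \mathcal{K}.
\]
By condition (3) of Lemma \ref{vertical}, every orbit of $\Theta_{n} R_{\alpha} \Theta_{n}^{-1}$ meets $O_{n}$ whenever $\alpha$ generates a dense subgroup of $\T^{2}$. This is an open condition, so it holds on a dense open set of $\alpha$. We take $\alpha_{n+1}$ to be an admissible point of this set near $\alpha_{n}$. We then choose $0 < \epsilon_{n+1} \leq \epsilon_{n}/2$ so that, for every diffeomorphism within $d_{\infty}$-distance $2\epsilon_{n+1}$ of $\varphi_{n}^{N}$, all orbits meet $O_{n}$. This completes stage $n$.

The limit $\varphi_{Z} = \lim_{n} \varphi_{n}^{Z}$ exists in $\Diff^{\infty}(M)$, uniformly in $Z$, and so depends continuously on $Z$. By the fourth choice, $\varphi_{N}$ is minimal. On the coordinates $(t,y)$, it acts as translation by $\alpha = \lim_{n} \alpha_{n}$.

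Next we compare the systems for different $Z$. For $x = (t,p,z)$, let $\T_{x}$ be the circle $\{ (t,y,p,z) \mid y \in \T \}$. The last coordinate of $\Theta_{n}^{-1}$ is constant on $\T_{x}$; call it $z_{n}(x)$. Since
\[
B_{n}^{Z} = B_{n-1}^{Z} \circ \Theta_{n} E_{n}^{Z} \Theta_{n}^{-1},
\]
the map $B_{n}^{Z}$ preserves $\T_{x}$ and acts there as a composition
\[
e_{1}^{Z} \circ \cdots \circ e_{n}^{Z},
\]
where $e_{n}^{Z}$ is the flow of $v_{n}$ on $\{ t \} \times \T$ for time $\chi_{n}^{Z}(z_{n}(x))$. By \eqref{length}, a level with $e_{n}^{Z} = \id$ will play the part of a contraction in \cite{DPS}.

Let $\Lambda$ be the set of $t$ which lie in $I_{n}$ for all but finitely many $n$. It has measure zero. If $t$ is in $I_{n}$, then $z_{n}(x) = z_{n-1}(x)$. If $t$ is in $\Lambda$, then the restriction of $\Theta_{n}$ to the slice $\{ t \} \times \T \times S^{3} \times N$ is independent of $n$ for large $n$, and we write $z_{\infty}(x)$ for the eventual value of $z_{n}(x)$.

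\begin{lemma}
\label{types}
For each $Z$ in $\mathcal{K}$, the uniform limits
\[
Q_{Z} = \lim_{n} B_{n}^{Z} (B_{n}^{\emptyset})^{-1}, \qquad P_{Z} = \lim_{n} (B_{n}^{Z})^{-1}
\]
exist. They preserve each circle $\T_{x}$, satisfy $P_{Z} Q_{Z} = P_{\emptyset}$, and are factor maps
\[
(M, \varphi_{\emptyset}) \xrightarrow{Q_{Z}} (M, \varphi_{Z}) \xrightarrow{P_{Z}} (M, \varphi_{N}).
\]
Each $x = (t,p,z)$ is of one of two types:
\begin{enumerate}
\item Type 1: either $t \notin \Lambda$, or $t \in \Lambda$ and $z_{\infty}(x) \in Z$. Then $P_{Z}$ is injective on $\T_{x}$.
\item Type 2: $t \in \Lambda$ and $z_{\infty}(x) \notin Z$. Then $Q_{Z}$ is injective on $\T_{x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $e_{n}^{Z}$ moves points by at most $4 l_{n-1}$, the limit $P_{Z}$ exists and
\begin{equation}
\label{tail}
d(P_{Z}, (B_{n}^{Z})^{-1}) \leq 8 \, l_{n}.
\end{equation}

The distance between the terms $n$ and $n+1$ of the sequence defining $Q_{Z}$ is the supremum, over $x$, of the distance on $\T_{x}$ between $B_{n}^{Z} e_{n+1}^{\emptyset}$ and $B_{n}^{Z} e_{n+1}^{Z}$. Suppose that $e_{n+1}^{Z} \neq e_{n+1}^{\emptyset}$. Then $t$ is in $I_{n+1}$ and, by \eqref{cutoff}, $d(z_{n+1}(x), Z) < 2^{-n-1}$. Hence $z_{n}(x) = z_{n+1}(x)$ and, by \eqref{cutoff} again, $e_{n}^{Z} = \id$. Thus $B_{n}^{Z} = B_{n-1}^{Z}$ on $\T_{x}$. As $e_{n+1}^{Z}$ and $e_{n+1}^{\emptyset}$ are within $8 l_{n}$ of each other, \eqref{length} bounds the distance by $2^{-n}$. So $Q_{Z}$ exists.

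Both maps are uniform limits of surjections preserving each $\T_{x}$, and so have the same two properties. Their $n$th approximations conjugate $\varphi_{n}^{\emptyset}$ to $\varphi_{n}^{Z}$ and $\varphi_{n}^{Z}$ to $\varphi_{n}^{N}$, and compose to $(B_{n}^{\emptyset})^{-1}$. These identities pass to the limit.

If $x$ is of Type 1, then $e_{n}^{Z} = \id$ for infinitely many $n$. Suppose that $u, u'$ in $\T_{x}$ have the same image under $P_{Z}$. For each such $n$, \eqref{tail} shows that $(B_{n-1}^{Z})^{-1}(u)$ and $(B_{n-1}^{Z})^{-1}(u')$ are within $16 l_{n}$ of each other. By \eqref{length}, $d(u,u') \leq 2^{-n}$. Hence $u = u'$.

If $x$ is of Type 2, then $e_{n}^{Z} = e_{n}^{\emptyset}$ for all large $n$. On $\T_{x}$, the sequence of homeomorphisms defining $Q_{Z}$ is then eventually constant.
\end{proof}

It follows that each $\varphi_{Z}$ is minimal. Indeed, $P_{Z}$ maps any non-empty closed invariant set onto $M$, because $\varphi_{N}$ is minimal. By Lemma \ref{types}, the set contains every point with $t \notin \Lambda$, and these points are dense.

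Each $E_{n}^{\emptyset}$ involves only $(t,y)$ and commutes with vertical diffeomorphisms. Hence $B_{n}^{\emptyset} = E_{1}^{\emptyset} \cdots E_{n}^{\emptyset}$ and $P_{\emptyset} = P \times \id$, for a surjection $P$ of $\T^{2}$. On each circle $\{ t \} \times \T$, the map $P$ is a uniform limit of orientation-preserving homeomorphisms, so its fibres are points or closed arcs. By Lemma \ref{types}, arcs occur only for $t$ in $\Lambda$. They do occur, as the choice of the $v_{n}$ shows that $P$ sends $\{ 0 \} \times [-l_{0}, l_{0}]$ to $(0,0)$. Lemma \ref{types} now gives the following description.
\begin{itemize}
\item[$(*)$] Two distinct points have the same image under $Q_{Z}$ if and only if they have the form $(t,y,p,z)$ and $(t,y',p,z)$, with $P(t,y) = P(t,y')$, $t \in \Lambda$ and $z_{\infty}(t,p,z) \in Z$.
\end{itemize}

Now let $Z$ be a non-empty closed subset of $\Sigma$. Let $\pi_{Z}$ be $P_{Z}$ followed by the projection to $\T^{2}$. It is a factor map onto translation by $\alpha$, and
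\[
\pi_{Z}^{-1}\{ (t,y) \} = Q_{Z} \left( P^{-1}\{ (t,y) \} \times S^{3} \times N \right).
\]
If $P^{-1}\{ (t,y) \}$ is a point, this set is homeomorphic to $S^{3} \times N$. If it is an arc, then $(*)$ says that $Q_{Z}$ collapses the copies of this arc over those $(p,z)$ with $z_{\infty}(t,p,z) \in Z$, and makes no other identifications. For large $n$, the homeomorphism of $S^{3} \times N$ given by $\Theta_{n}^{-1}$ at $t$ carries the set of these $(p,z)$ onto $S^{3} \times Z$. So the fibre is homeomorphic to $Y_{Z}$. This proves part (1) of Theorem \ref{family}.

For part (2), we construct symmetries of $\varphi_{\emptyset}$. For $t$ in $\Lambda$ and $\xi$ in $\Sigma$, let
\[
M_{t, \xi} = \{ (t,y,p,z) \mid z_{\infty}(t,p,z) = \xi \}.
\]
Let $G$ be the set of pairs $(\Psi, h)$ in $\Homeo(M) \times H$ such that
\begin{enumerate}[(i)]
\item $\Psi$ commutes with $\varphi_{\emptyset}$,
\item $\Psi$ has the form $(t,y,p,z) \mapsto (t, y, \Psi_{t}(p,z))$,
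\item $\Psi(M_{t,\xi}) = M_{t, h(\xi)}$, for all $t$ in $\Lambda$ and $\xi$ in $\Sigma$.
\end{enumerate}
As $z_{\infty}$ is continuous on each slice, $G$ is a closed subgroup, and hence a Polish group.

\begin{lemma}
\label{lift}
The projection from $G$ to $H$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{oldgen}, the limit $\Psi^{(i)} = \lim_{n} \Theta_{n} \psi_{i} \Theta_{n}^{-1}$ exists in $\Homeo(M)$. Each term has the form in (ii), so it commutes with $B_{n}^{\emptyset}$ and equals $\Theta_{n}^{\emptyset} \psi_{i} (\Theta_{n}^{\emptyset})^{-1}$. It therefore commutes with $\varphi_{n}^{\emptyset}$. Thus $\Psi^{(i)}$ satisfies (i) and (ii). On a slice with $t$ in $\Lambda$ the sequence is eventually constant, so $\Psi^{(i)}$ changes $z_{\infty}$ by $g_{i}$, which restricts to $h_{i}$ on $\Sigma$. Hence $(\Psi^{(i)}, h_{i})$ is in $G$.

Let $\mu = \sup_{n} \mu_{n}$. By \eqref{modulus}, we have $\mu \leq \max \{ \mu_{0}, \ldots, \mu_{n}, 2^{-n} \}$ for every $n$, so $\mu(\delta)$ tends to $0$ with $\delta$. From \eqref{newgen} and \eqref{oldgen},
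\[
\Vert \Psi^{(i)} \Vert \leq \mu(|h_{i}|) + 3 \cdot 2^{-i}.
\]
Given a neighbourhood of the identity in $G$, there is therefore $\delta > 0$ such that it contains $(\Psi^{(i)}, h_{i})$ whenever $|h_{i}| < \delta$ and $i$ is large. These $h_{i}$ are dense in $\{ |h| < \delta \}$.

By translation, the projection of every non-empty open subset of $G$ is somewhere dense. Hence the preimage of a closed nowhere dense subset of $H$ has empty interior. By Baire's theorem, the image of $G$ is not meagre. It is an analytic subgroup, so it has the Baire property and is open by Pettis's theorem \cite[21.6 and 9.9]{Kec}. An open subgroup is closed, and this one contains every $h_{i}$. So it equals $H$.
\end{proof}

Given $h$ in $H$, take $\Psi$ with $(\Psi, h)$ in $G$. By (ii), (iii) and $(*)$, two points are identified by $Q_{Z}$ exactly when their images under $\Psi$ are identified by $Q_{h(Z)}$. Both are quotient maps, so there is a homeomorphism $F$ of $M$ with $F Q_{Z} = Q_{h(Z)} \Psi$. By (i), $F$ conjugates $\varphi_{Z}$ to $\varphi_{h(Z)}$. This proves part (2).

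For part (3), we first claim that $S^{3} \times Z \times \{ 0 \}$ is exactly the set of points of $Y_{Z}$ having no open neighbourhood which is a manifold, possibly with boundary. Let $m = \dim (S^{3} \times N)$. Away from that set, $Y_{Z}$ is an $(m+1)$-manifold whose boundary consists of the graphs $v = d(z,Z)$ and $v = -d(z,Z)$. Suppose that a point of the set has a connected open neighbourhood $U$ which is a manifold. As $Z$ is nowhere dense in $N$, the dimension of $U$ is $m+1$, and the relatively closed set $\partial U$ contains all points of both graphs which lie in $U$. By invariance of domain, the part of the upper graph in $U$ is open in the $m$-manifold $\partial U$. So, near our point, the lower graph lies in the upper one. This gives $Z$ an interior point, a contradiction which proves the claim.

Now suppose that $F$ is a homeomorphism with $F \varphi_{Z} = \varphi_{Z'}^{\pm 1} F$. The continuous map $\pi_{Z'} F \mp \pi_{Z}$ from $M$ to $\T^{2}$ is $\varphi_{Z}$-invariant, and hence constant. So $F$ carries each fibre of $\pi_{Z}$ onto a fibre of $\pi_{Z'}$. Since $Y_{Z}$ is not a manifold, it must be homeomorphic to $Y_{Z'}$. By the claim, $S^{3} \times Z$ and $S^{3} \times Z'$ are homeomorphic. Theorem \ref{family} is proved.

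To deduce Theorem \ref{main}, we must represent arbitrary compact metric spaces by subsets of $\Sigma$.

\begin{lemma}
\label{coding}
There is a Borel map $K \mapsto Z_{K}$, from the non-empty closed subsets of $[0,1]^{\N}$ to the non-empty closed subsets of the closed ball of radius $1/5$ about $0$ in $\R^{4}$, such that
\begin{enumerate}
\item if $K$ and $K'$ are homeomorphic, then so are $Z_{K}$ and $Z_{K'}$,
\item if $S^{3} \times Z_{K}$ and $S^{3} \times Z_{K'}$ are homeomorphic, then so are $K$ and $K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a dense sequence $(f_{i})$ in $C([0,1]^{\N}, \R)$. By Tietze's theorem, each of its tails restricts to a dense sequence in $C(K, \R)$, for every $K$. For $\omega$ in $\Omega = \{ -1, 1 \}^{\N}$ and $x$ in $[0,1]^{\N}$, let
\[
\ell(\omega, x) = \sum_{i} \left( |f_{i}(x)| - \omega_{i} f_{i}(x) \right) \in [0, \infty].
\]
For each $x$, there is $\omega$ with $\ell(\omega, x) = 0$. For each $\omega$, there is at most one $x$ with $\ell(\omega, x) < \infty$. Indeed, if $x \neq x'$, then $f_{i}(x) > 1$ and $f_{i}(x') < -1$ for infinitely many $i$, so $\ell(\omega,x) + \ell(\omega,x') = \infty$.

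Fix an embedding $\iota: \Omega \rightarrow [0,1]$ and let $J \subseteq \R^{3}$ be the compact set of points
\[
\zeta = [\omega, \omega', u] = ( (1-u) \iota(\omega), u \, \iota(\omega'), u), \qquad \omega, \omega' \in \Omega, \quad 0 \leq u \leq 1.
\]
This is the join of two Cantor sets. The coordinate $\omega$ is defined and continuous where $u < 1$, and so is $\omega'$ where $u > 0$. The functions $a_{i}(\zeta) = (1-u)\omega_{i} + u \omega_{i}'$ are continuous on $J$. Put
\[
L(\zeta, x) = \sum_{i} \left( |f_{i}(x)| - a_{i}(\zeta) f_{i}(x) \right) = (1-u) \ell(\omega, x) + u \, \ell(\omega', x),
\]
where $0 \cdot \infty = 0$. As a sum of non-negative continuous functions, $L$ is lower semicontinuous. Hence
\[
W_{K} = \{ (\zeta, x, v) \in J \times K \times \R \mid L(\zeta, x) \leq v \}
\]
is closed in $J \times K \times [0, \infty)$. On $W_{K}$, the point $\zeta$ determines $x$. So the map
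\[
(\zeta, x, v) \mapsto (10 + v)^{-1} (\zeta, 1) \in \R^{4}
\]
is injective. It extends to an embedding of the one-point compactification of $W_{K}$ which sends $\infty$ to $0$. Let $Z_{K}$ be the image; it lies in the required ball. By lower semicontinuity and compactness, the set $\{ (K, z) \mid z \in Z_{K} \}$ is closed. So $K \mapsto Z_{K}$ is upper semicontinuous, and in particular Borel.

To prove (1), let $F: K \rightarrow K'$ be a homeomorphism. All tails of the sequences $(f_{i}|_{K})$ and $(f_{i} \circ F)$ are dense in $C(K, \R)$. Match their terms by a back-and-forth argument, with error at most $2^{-j}$ at step $j$. This gives a permutation $\sigma$ of $\N$ with
\[
\sum_{i} \sup_{x \in K} |f_{\sigma(i)}(F(x)) - f_{i}(x)| < \infty.
\]
Permuting the coordinates of $\omega$ and $\omega'$ gives a homeomorphism $\sigma_{*}$ of $J$ with $a_{\sigma(i)} \circ \sigma_{*} = a_{i}$. Comparing the series term by term, we find that
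\[
L(\sigma_{*}\zeta, F(x)) = L(\zeta, x) + \Delta(\zeta, x),
\]
where $\Delta$ is a uniformly convergent sum of continuous real functions on $J \times K$. Hence $(\zeta, x, v) \mapsto (\sigma_{*}\zeta, F(x), v + \Delta(\zeta,x))$ is a homeomorphism from $W_{K}$ onto $W_{K'}$. It extends to the one-point compactifications.

To prove (2), we recover $K$ from the topology of $S^{3} \times Z_{K}$. As $Z_{K}$ is star-shaped about $0$, each point of $S^{3} \times \{ 0 \}$ has arbitrarily small connected neighbourhoods. No other point does. For consider $([\omega, \omega', u], x, v)$ in $W_{K}$ with $u < 1$, the case $u > 0$ being symmetric. Take $i$ large with $|f_{i}(x)|$ small, change the sign of $\omega_{i}$ and increase $v$ by $2|f_{i}(x)|$. This gives arbitrarily close points of $W_{K}$ with a different $\omega$. On the other hand, $\omega$ is constant on every connected subset of $S^{3} \times W_{K}$ on which $u < 1$. Thus the topology of $S^{3} \times Z_{K}$ singles out the subspace $S^{3} \times W_{K}$.

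The projection from $S^{3} \times W_{K}$ to $K$ is a quotient map, since its restriction to the compact set $\{ v = 0 \}$ is onto. We claim that its fibres are the path components. Near any time, one of $\omega, \omega'$ is defined and constant along a given path, and it determines $x$. So $x$ is constant along paths. Conversely, fix $x$. The set of $\zeta$ with $L(\zeta,x) < \infty$ is the join of two copies of $\{ \omega \mid \ell(\omega, x) < \infty \}$. Any two of its points are linked by at most three segments of this join, along which $L(\cdot, x)$ is bounded. Two points of $W_{K}$ over $x$ can therefore be joined by raising $v$, following these segments and lowering $v$. This proves the claim. So $K$ is the space of path components of $S^{3} \times W_{K}$, with the quotient topology.
\end{proof}

We now prove Theorem \ref{main}, so that $k \geq 8$. Write $\R^{k} = \R^{4} \times \R^{k-4}$ and regard $\R^{4}$ also as a subspace of $\R^{k-4}$. Suppose that $Z$ and $Z'$ are closed subsets of the ball of radius $1/5$ in $\R^{4}$ and that $F: Z \rightarrow Z'$ is a homeomorphism. We use Klee's trick \cite{Klee} to find $h$ in $H$ with $h(Z \times \{ 0 \}) = Z' \times \{ 0 \}$.

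Extend $F$ and $F^{-1}$ to continuous maps $b: \R^{4} \rightarrow \R^{k-4}$ and $b': \R^{k-4} \rightarrow \R^{4}$ which have norm at most $1/5$ and vanish outside the balls of radius $2/5$. Let $\kappa$ be smooth, equal to $1$ on $[0,1/5]$ and to $0$ on $[3/5, \infty)$, with $|\kappa'| \leq 3$. Consider
\[
(x, x') \mapsto (x, x' + \kappa(|x'|) b(x)), \qquad
(x, x') \mapsto (x - \kappa(|x|) b'(x'), x').
\]
Each is a homeomorphism, because in the variable which moves it differs from the identity by a contraction. Each has compact support in the open unit ball. If $b$ and $b'$ are smooth, scaling them to zero shows that the two maps are in $H_{0}$. By approximation, they are in $H$ in general. The first followed by the second sends $(x, 0)$ to $(0, F(x))$, for $x$ in $Z$. The same construction for $\id_{Z'}$ carries $Z' \times \{ 0 \}$ onto $\{ 0 \} \times Z'$, and composing with its inverse gives $h$.

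Finally, regard $Z_{K}$ as the subset $Z_{K} \times \{ 0 \}$ of $\R^{k} \subseteq \Sigma$. Then $K \mapsto \varphi_{Z_{K}}$ is a Borel map into the minimal elements of $\Diff^{\infty}(M)$, and hence into those of $\Diff^{r}(M)$. If $K$ and $K'$ are homeomorphic, then $\varphi_{Z_{K}}$ and $\varphi_{Z_{K'}}$ are conjugate, by Lemma \ref{coding}(1), the last paragraph and Theorem \ref{family}(2). If these diffeomorphisms are flip conjugate, then $K$ and $K'$ are homeomorphic, by Theorem \ref{family}(3) and Lemma \ref{coding}(2). So the relation of Example \ref{ziel} is Borel reducible both to conjugacy and to flip conjugacy. Together with Example \ref{upper}, this proves Theorem \ref{main}.

\end{document}
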